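\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}{Property}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\etal}{{\em et al.\ }}
\newenvironment{proof}{{\bf Proof:\ }}{\hfill$\Box$\medskip}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Exact planar distance queries in constant time\\ and almost linear space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We give an exact distance oracle for undirected planar graphs with $n$ vertices and
arbitrary non-negative edge weights. For every fixed $\eps>0$, the oracle has size
$O(n^{1+\eps})$ and answers a query in worst-case constant time. To our knowledge, this
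is the first oracle for weighted planar graphs that has both constant query time and
truly subquadratic size. For unweighted graphs, it improves on the size
$O(n^{5/3+\eps})$ achieved by Fredslund-Hansen, Mozes and Wulff-Nilsen~\cite{FMW21}.
Earlier oracles of size $O(n^{1+\eps})$ had polylogarithmic query time. Our main tool is
a constant time method for point location among shortest paths.
\end{abstract}

\section{Introduction}

An exact distance oracle stores a weighted graph so that the distance between any two
query vertices can be reported quickly. A table of all distances answers in constant time,
at the price of quadratic space, while the graph itself takes little space but must be
searched at every query. The purpose of an oracle is to come close to the speed of the
first solution within the space of the second.

Planar graphs are the setting in which this goal has been pursued the longest. Following
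the introduction of Voronoi diagrams to the area by Cabello~\cite{Ca17}, a sequence of papers
brought the space down to $n^{1+o(1)}$, with polylogarithmic query
time~\cite{CDW17,GMWW18,CGMW19,LP21,CGL23}. All these oracles locate the target vertex in a
Voronoi diagram by a binary search, and so all of them spend at least logarithmic time.

Constant query time has proved much harder to attain. For weighted planar graphs, the best
bound known to us saves less than a logarithmic factor over the full table~\cite{Wu10}.
This leaves a basic question: Is there an exact oracle for weighted planar graphs with
constant query time and size $O(n^{2-\delta})$, for some $\delta>0$?

In this paper we answer the question for undirected graphs, and show that $\delta$ may be
taken arbitrarily close to $1$. For every $\eps>0$ we construct an oracle of size
$2^{O(1/\eps)}n^{1+\eps}$ with query time $2^{O(1/\eps)}$.

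\paragraph{Related work.}
The first tradeoffs for exact planar oracles are due to Arikati \etal\cite{ACC96} and
Djidjev~\cite{Dj96}. Fakcharoenphol and Rao~\cite{FR06} obtained space $\Ot(n)$ with query
time $\Ot(\sqrt n)$, and Mozes and Sommer~\cite{MS12} obtained space $S$ with query time
$\Ot(n/\sqrt S)$. Cohen-Addad, Dahlgaard and Wulff-Nilsen~\cite{CDW17} achieved query time
$O(\log n)$ in space $O(n^{5/3})$, which Gawrychowski \etal\cite{GMWW18} reduced to
$O(n^{3/2})$. Charalampopoulos \etal\cite{CGMW19} reached space $n^{1+\eps}$ with
polylogarithmic query time, and Long and Pettie~\cite{LP21} reached space $n^{1+o(1)}$ with
query time $\log^{2+o(1)}n$; see also~\cite{CGL23}.

As for constant query time, Wulff-Nilsen~\cite{Wu10} gave an oracle of size
$O(n^2(\log\log n)^4/\log n)$. Fredslund-Hansen, Mozes and Wulff-Nilsen~\cite{FMW21} obtained
size $O(n^{5/3+\eps})$ for unweighted undirected graphs. They use a bound of Li and
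Parter~\cite{LiPa19} on the number of distance patterns along a face, which depends on the
weights being small integers. Subquadratic oracles are also known for minor-free graphs, with
constant query time in the unweighted undirected case~\cite{LW24} and logarithmic query time
in the weighted case~\cite{KZ25}.

More is known when approximate answers are acceptable. Klein~\cite{Kl02} and
Thorup~\cite{Th04} gave near-linear planar oracles for any fixed stretch above $1$, and Le
and Wulff-Nilsen~\cite{LW21} achieved linear space with query time depending only on the
stretch. For doubling metrics, Bartal, Gottlieb, Kopelowitz, Lewenstein and
Roditty~\cite{BGKLR11} gave an approximate oracle whose query time is an absolute constant.

\paragraph{Our contribution.}
Our bounds are compared to the earlier ones in Table~\ref{tab:results}. We obtain them by
carrying the strategy of Bartal \etal\cite{BGKLR11} over to exact planar distances. Their
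query must find one level in a hierarchy, a task that is naturally solved by binary search.
They instead narrow the range of candidates in a constant number of steps. A point keeps a
short code for each of the few neighborhoods it takes part in, and the final step is a lookup
in a table which the packing property keeps small.

We treat the binary search in a Voronoi diagram in the same way. Each step narrows a range by
a factor of $k=n^{\Theta(\eps)}$. A face of the graph keeps a code only for the few ranges
that are relevant to it, and the diagram keeps a table indexed by these codes. The role of
the packing property is played by the fact that $q$ shortest paths divide a disc in only
$O(q^2)$ ways. The difficulty is that there are many diagrams, while the codes must be
computed once and serve all of them in almost linear space. The resulting point location
structure (Theorem~\ref{thm:locator}) is our main technical contribution.

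Several other ingredients have known sources. The reduction of a distance query to a few
levels of Voronoi point location follows~\cite{GMWW18,CGMW19}. Regions bounded by a few
shortest paths come from~\cite{Kl02,Th04}. Lemma~\ref{lem:restrict} rests on Klein's
observation~\cite{Kl05} that an edge enters and leaves the shortest path tree $O(1)$ times as
the source moves around a face, and is close to the recursion over intervals of sources of
Das \etal\cite{DKPW22}. The idea of refining the two endpoints of a segment digit by digit
appears in the geometric point location structure of Chan and P\u{a}tra\c{s}cu~\cite{CP09}.

Our proof does not cover directed graphs, since it uses Property~\ref{prop:meet} below. The
preprocessing takes polynomial time, and we have not tried to optimize it.

\begin{table}
\small
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{||c|c|c|c|c||}
\hline
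 & Reference & Graphs & Query time & Space \\
\hline\hline
1 & \cite{GMWW18} & weighted, directed & $O(\log n)$ & $O(n^{3/2})$ \\
\hline
2 & \cite{LP21,CGL23} & weighted, directed & $\log^{2+o(1)}n$ & $n^{1+o(1)}$ \\
\hline
3 & \cite{Wu10} & weighted, directed & $O(1)$ & $O(n^2(\log\log n)^4/\log n)$ \\
\hline
4 & \cite{FMW21} & unweighted, undirected & $O(1)$ & $O(n^{5/3+\eps})$ \\
\hline\hline
5 & Corollary~\ref{cor:const} & weighted, undirected & $O(1)$ & $O(n^{1+\eps})$ \\
\hline
6 & Corollary~\ref{cor:slow} & weighted, undirected & any $\omega(1)$ & $n^{1+o(1)}$ \\
\hline
\end{tabular}
\caption{Exact distance oracles for planar graphs, for fixed $\eps>0$.}\label{tab:results}
\end{table}

\paragraph{Paper outline.}
Section~\ref{sec:prelim} fixes notation and recalls standard tools.
Section~\ref{sec:backbone} describes the decomposition on which the oracle is built, and
Section~\ref{sec:main} gives the oracle. The oracle calls a point location structure, which
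is the subject of Section~\ref{sec:locate}. That structure in turn relies on a search among
the chords of a disc, developed in Section~\ref{sec:technical}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model and parameters.}
We work in the word RAM model with words of $\Theta(\log n)$ bits, and measure space in words.
A stored distance counts as one word, and a query only adds and compares distances. We fix an
integer $1\le L\le\log_2 n$, and let $k$ be the least power of two with $k\ge32$ and
$k^L\ge6n$. Then $k=O(n^{1/L})$ and $k^L=n^{O(1)}$. All hidden constants are absolute. We
freely use static dictionaries with linear space and worst-case constant lookup
time~\cite{FKS84}.

\paragraph{Blocks and rank queries.}
A {\em block} of level $\ell$ is an interval of integers
$[ik^\ell,(i+1)k^\ell)\subseteq[0,k^L)$. A block of positive level has $k$ {\em children},
which are the blocks of the next lower level that it contains. A rank query on a multiset of
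$q\ge1$ numbers in $[0,k^L)$ asks how many of them are at most a given number. It can be
answered in $O(L)$ time and $O(qkL)$ space, by a trie on the blocks that contain an element.

\paragraph{Shortest paths.}
Let $G=(V,E)$ be the input graph, with $n\ge4$. We add edges so that $G$ becomes a simple plane
triangulation, and refer to its $2n-4$ faces as {\em triangles}. The new edges receive a weight
larger than the total weight of the old ones, so that they affect only pairs that were
disconnected, and these pairs can be recognized from their distance. We write $d(u,v)$ for
the distance in $G$.

In order to choose paths, we add $\eta2^i$ to the weight of the $i$-th edge, for a sufficiently
small $\eta>0$. Every pair $u,v$ then has a unique shortest path $\pi(u,v)$, and its unperturbed
length is $d(u,v)$. The paths that start at $u$ form the shortest path tree $T_u$. Since the
graph is undirected, uniqueness gives the following.

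\begin{property}\label{prop:meet}
If two shortest paths meet, then their intersection is a subpath of both.
\end{property}

\paragraph{Dual trees.}
If $T$ is a spanning tree of a connected plane graph, then the edges outside $T$ form a spanning
tree $T^*$ of the dual graph. We identify an edge with its dual. For $e\in T^*$, the two
components of $T^*-e$ consist of the faces on the two sides of the fundamental cycle of $e$. In
the triangulation $G$, the tree $T^*$ has maximum degree at most $3$. We also recall that the
parity of the number of times a dual path crosses a given closed walk, counted with
multiplicity, depends only on the two ends of the dual path.

\paragraph{Separators.}
We use the following theorem of Lipton and Tarjan~\cite{LT80}. There is a constant $c_0\ge1$ such
that every planar graph on $m$ vertices, with non-negative vertex costs of total at most $1$,
has a set of at most $c_0\sqrt{km}$ vertices whose removal leaves components of cost at most
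$1/k$ each. The set can be found in polynomial time.

\section{Construction backbone}\label{sec:backbone}

The backbone of the oracle is a shallow tree decomposition of $G$. Recall that this is a tree
whose nodes $t$ carry {\em bags} $B_t\subseteq V$, such that both ends of every edge lie in a
common bag, and the bags containing any one vertex form a non-empty subtree.

\begin{lemma}\label{lem:decomp}
$G$ has a rooted tree decomposition of depth at most $2L$, with $2^{O(L)}n$ nodes, in which
$\sum_t|B_t|^2\le2^{O(L)}k^3n$.
\end{lemma}

\begin{proof}
Let $m_j=n(5/k)^j$, and let $h$ be the first index with $m_h\le c_0^2k^3$. Since
$5/k\le k^{-1/2}$, we have $h\le2L$. Each node at depth $j$ will be given sets
$W\subseteq X\subseteq V$ with
$$|X|\le m_j\qquad\mbox{and}\qquad|W|\le c_0k\sqrt{m_j}.$$
The root has $X=V$ and $W=\emptyset$. A node at depth $h$ is a leaf, and its bag is $X$.

At depth $j<h$, give every vertex of $X$ the cost $1/(2|X|)$, and every vertex of $W$ an
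additional cost $1/(2|W|)$. Let $S$ be the separator of $G[X]$ for these costs. The bag of the
node is $W\cup S$. Gather the components of $G[X]-S$ greedily into at most $k$ groups $Y_i$,
each of cost at most $2/k$, and create a child with $X_i=Y_i\cup S$ and
$W_i=(Y_i\cap W)\cup S$ for every group. As $m_j>c_0^2k^3$ and $k\ge32$,
$$|X_i|\le\frac{4m_j}{k}+c_0\sqrt{km_j}\le m_{j+1},\qquad
|W_i|\le(4+\sqrt k)\,c_0\sqrt{m_j}\le c_0k\sqrt{m_{j+1}}.$$

Every edge of $G[X]$ lies in $S$ or in some $X_i$. A vertex of $W\cup S$ is in the bag of every
child that receives it, and any other vertex of $X$ passes to exactly one child. Hence we have
a tree decomposition. There are at most $k^j=5^jn/m_j$ nodes at depth $j$, and $m_j\ge1$ for
$j\le h$. Finally, a bag at depth $j$ has squared size $O(k^2m_j)$ if $j<h$, and
$O(k^3m_h)$ if $j=h$. The bounds follow by summing over $j$.
\end{proof}

\paragraph{Structural lemma.}
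A query will move from bag to bag along the shortest path. For this it needs to know where the
path leaves the current bag for the last time. Fix a set $Z\subseteq V$ and a source $x\in Z$,
and let the {\em color} of a vertex $v$ be the last vertex of $Z$ on $\pi(x,v)$. The color
classes are subtrees of $T_x$, and are the cells of a Voronoi diagram. The following lemma shows
that a coarse partition of the dual tree nearly determines the color.

\begin{lemma}\label{lem:colors}
There is a set $D$ of at most $24|Z|$ edges of $T_x^*$ such that, for every component of
$T_x^*-D$, the vertices of its triangles have at most three colors in total.
\end{lemma}

\begin{proof}
We may assume that $|Z|\ge2$. Suppose that $\tau$ triangles have three colors. Place a new vertex
in each of them and join it to the three corners, contract every color class, and keep only the
new edges. The result is a simple bipartite planar graph, so $3\tau\le2(\tau+|Z|)$ and
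$\tau\le2|Z|$. Further, exactly $|Z|-1$ edges of $T_x$ join two different colors.

Mark the triangles with three colors, and the triangles incident to one of these edges of $T_x$.
Let $S$ be the minimal subtree of $T_x^*$ containing the marked triangles, and mark also the
nodes that have degree $3$ in $S$. At most $8|Z|$ triangles are now marked. Let $D$ consist of
the edges of $T_x^*$ incident to them. A marked triangle is a component by itself, so it remains
to consider a component $C$ of unmarked triangles.

An unmarked triangle with two colors has exactly two bichromatic edges, and both belong to
$T_x^*$. Across each of them lies either a marked triangle, or an unmarked triangle with the same
two colors. As $T_x^*$ has no cycle, following these edges in both directions gives a path in $S$
between two marked triangles, all of whose inner nodes are unmarked and have the same two colors.
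Now $C\cap S$ is connected and all its nodes have degree $2$ in $S$. Hence, if $C$ has a
triangle with two colors, then $C\cap S$ is exactly the interior of the path through that triangle.
So all such triangles of $C$ have the same pair of colors. The other triangles of $C$ are
monochromatic. Since $C$ is connected and adjacent triangles share vertices, $C$ has at most two
colors.
\end{proof}

\begin{definition}
Let $x\in V$ and let $D$ be a set of edges of $T_x^*$. A {\em locator} for $(x,D)$ is a structure
that is given a triangle $f$, and returns the index of the component of $T_x^*-D$ that contains $f$.
\end{definition}

\section{Oracle queries in $O(1)$ time}\label{sec:main}

In this section we prove the following theorem.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected planar graph with $n$ vertices and non-negative edge weights, and let
$1\le L\le\log_2n$ be an integer. There is an exact distance oracle for $G$ of size
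$2^{O(L)}n^{1+12/L}$, with worst-case query time $2^{O(L)}$. It can be constructed in polynomial time.
\end{theorem}

We will use Theorem~\ref{thm:locator} of Section~\ref{sec:locate}. It states that, in the presence
of one common structure of size $O(nkL^3)$, every pair $(x,D)$ has a locator of size
$O((|D|+1)k^9L^4)$ with query time $O(L^3)$.

\subsection{The oracle}

\paragraph{Construction.}
We build the common structure and the tree decomposition of Lemma~\ref{lem:decomp}. Every node
records its ancestors. Every vertex $v$ records an incident triangle $f(v)$, and a node $t(v)$
whose bag contains $v$. For each node $t$ we store a dictionary of $B_t$, and the distances in $G$
between all pairs of vertices of $B_t$.

For each node $t$ and each $x\in B_t$, we apply Lemma~\ref{lem:colors} with $Z=B_t$. We store a
locator for the resulting pair $(x,D)$, together with the list of colors of each component. The
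total space is
$$O(nkL^3)+2^{O(L)}n+O(k^9L^4)\sum_t|B_t|^2\le2^{O(L)}k^{12}n=2^{O(L)}n^{1+12/L}.$$
Every part of the construction, here and in the later sections, is computed directly from its
definition in polynomial time.

\paragraph{Oracle query.}
Given $u$ and $v$, we list the path from $t(u)$ to $t(v)$ in the decomposition, which has at most
$4L$ edges. For a node $t$ on this path and a vertex $x\in B_t$, the following procedure returns
$d(x,v)$. We call it with $t=t(u)$ and $x=u$.

If $v\in B_t$, we return the stored distance. Otherwise, let $t'$ be the next node on the path.
We query the locator of $t$ and $x$ with the triangle $f(v)$, and read off at most three colors.
For each of these colors $z$ that belongs to $B_{t'}$, we compute $d(z,v)$ by a recursive call at
$t'$. We return the least of the values $d(x,z)+d(z,v)$.

\paragraph{Correctness and query time.}
Each value considered is at least $d(x,v)$. Let $z$ be the color of $v$. It is among the colors
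that were read, and it satisfies $d(x,z)+d(z,v)=d(x,v)$. So we need only check that $z\in B_{t'}$.
The part of $\pi(x,v)$ after $z$ is connected, contains $v$, and avoids $B_t$. Therefore all bags
that meet it lie on the same side of $t$ as $t(v)$. One of these bags contains the edge of
$\pi(x,v)$ that leaves $z$. Since $z$ is in this bag and in $B_t$, it is in $B_{t'}$ as well.

The recursion has depth at most $4L$ and branches at most three ways, and each call takes
$O(L^3)$ time. The query time is $2^{O(L)}$, which completes the proof of Theorem~\ref{thm:main}.

\subsection{Choices of parameters}

Rows 5 and 6 of Table~\ref{tab:results} are two special cases. The first takes
$L=\lceil12/\eps\rceil$.

\begin{corollary}\label{cor:const}
For every fixed $\eps>0$, weighted undirected planar graphs have an exact distance oracle of size
$O(n^{1+\eps})$ and query time $O(1)$.
\end{corollary}

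For the second, we let $L$ tend to infinity slowly enough that $2^{O(L)}=O(\min\{g(n),\log n\})$.

\begin{corollary}\label{cor:slow}
For every function $g(n)$ that tends to infinity, weighted undirected planar graphs have an exact
distance oracle of size $n^{1+o(1)}$ and query time $O(g(n))$.
\end{corollary}

\section{Point location in $O(1)$ time}\label{sec:locate}

In this section we construct the locators.

\begin{theorem}\label{thm:locator}
There is a common structure for $G$, of size $O(nkL^3)$, with the following property. For every
$x\in V$ and every set $D$ of edges of $T_x^*$, there is a locator for $(x,D)$ that occupies
$O((|D|+1)k^9L^4)$ additional words and has query time $O(L^3)$.
\end{theorem}

A locator works in three steps. The first reduces the problem to $O(L)$ instances with at most
$2k$ edges each. For such an instance, the second step finds a region that contains the query
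triangle, and in which no fundamental cycle begins or turns back. The cycles pass through this
region as chords, and the third step locates the triangle among these chords.

\paragraph{Common structure.}
Fix a vertex $\rho$. A {\em region} is a subtree $R$ of $T_\rho^*$, and its {\em border edges} are
the edges of $T_\rho^*$ that have exactly one end in $R$. Starting with the entire tree, we split
regions in two until only single triangles remain. A region with at most three border edges is
split at an edge that leaves at most $3/4$ of its nodes on either side. A region with four border
edges is split at an edge that leaves two of them on either side. Both kinds of edges exist because
degrees are at most $3$. Every region then has at most four border edges, and the recursion has
depth $O(\log n)$. We retain the root, the leaves, and every $(\log_2k)$-th level. This gives a
hierarchy of depth $O(L)$ in which a region has at most $k$ children. Each triangle records the
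regions that contain it.

Let $R$ be a region other than the root, with $j\le4$ border edges. Let $\Gamma_R$ be the union of
these edges and the at most eight paths in $T_\rho$ from $\rho$ to their endpoints. The graph
$\Gamma_R$ is connected and has $j+1$ faces. Deleting the border edges from $T_\rho^*$ leaves $j+1$
components, and none of them crosses $\Gamma_R$. Hence the triangles of $R$ make up exactly one face
of $\Gamma_R$. The vertices and edges of $G$ that lie in this open face are {\em interior} to $R$.

Cut $G$ along $\Gamma_R$ and keep this face. We obtain a triangulated disc $H_R$, whose inner faces
are the triangles of $R$. Its outer cycle is the boundary walk of the face, with a separate copy for
each occurrence of a vertex or an edge. Interior vertices and edges have one copy each. The disc
inherits the perturbed weights of $G$. We perturb these once more, so that shortest paths in $H_R$
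are unique, and so slightly that a path which was already the unique shortest path remains so. For
every $H_R$ we store the structure of Lemma~\ref{lem:chords} (see Section~\ref{sec:technical}), which
has size $O(|R|kL^2)$. The regions of one level are disjoint, so the total size is $O(nkL^3)$.

\paragraph{Step 1.}
We build a search tree whose nodes are subtrees $C$ of $T_x^*$, beginning with $T_x^*$ itself.
If $C$ contains no edge of $D$, it lies in one component of $T_x^*-D$. It is then a leaf of the search
tree, and stores the index of that component.

Suppose that $C$ contains $q\ge1$ edges of $D$. Root $C$ at one of its leaves. Repeatedly choose a
lowest node whose remaining subtree has more than $q/k$ edges of $D$, and cut the at most two edges to
its children. Each round removes more than $q/k$ edges of $D$. So in the end we have cut a set $F$ of
at most $2k$ edges, and every part of $C-F$ has at most $q/k$ edges of $D$. These parts are the children
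of $C$. They lie in different components of $T_x^*-F$, so a locator for $(x,F)$ directs a triangle of
$C$ to the correct child.

As $|D|<k^L$, the search tree has depth at most $L$ and at most $|D|L$ inner nodes. It therefore
suffices to give, for $|F|\le2k$, a locator for $(x,F)$ of size $O(k^9L^3)$ and query time $O(L^2)$.

\paragraph{Step 2.}
Choose one triangle incident to $x$, and one triangle incident to each edge of $F$. Call a region
{\em busy} if it contains a chosen triangle. There are $O(kL)$ busy regions. Given a triangle $f$, we
descend through the regions containing $f$, until we reach either a busy leaf or a region $R$ that is
not busy. This takes $O(L)$ time with a dictionary. For a busy leaf, the answer is stored explicitly.
Otherwise $R$ is one of the $O(k^2L)$ non-busy children of busy regions, and for each of these we store
the structure described next.

\paragraph{Step 3.}
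Let $R$ be a region that is not busy. If a vertex or an edge is interior to $R$, then all triangles
incident to it belong to $R$. Hence $x$, the edges of $F$, and their endpoints are not interior to $R$.

Let $y$ be an endpoint of an edge of $F$, and break $\pi(x,y)$ at all its vertices that lie on
$\Gamma_R$. We call the pieces that are made of interior edges the {\em passages} of $\pi(x,y)$. Both
ends of a passage are on $\Gamma_R$, since $x$ and $y$ are not interior. By Property~\ref{prop:meet},
$\pi(x,y)$ meets each of the at most eight tree paths of $\Gamma_R$ in a subpath, and so it has at most
seven passages. Altogether there are $O(k)$ passages.

A passage has a unique copy in $H_R$, and this copy joins two vertices of the outer cycle. Any other
path in $H_R$ between these two vertices corresponds to a different walk in $G$ between the ends of the
passage, and is therefore longer. So the copy is the shortest path in $H_R$ between its ends. In the
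language of Section~\ref{sec:technical}, it is a {\em chord} of $H_R$.

\begin{claim}\end{claim}
\vspace{-2.2em}
\begin{quote}
\begin{enumerate}
\item No two passages have four distinct ends that alternate around the outer cycle of $H_R$.
\item If two triangles of $R$ are enclosed by the same passages, then they lie in the same component
of $T_x^*-F$.
\end{enumerate}
\end{quote}

\begin{proof}
(i) Two such passages would have a common vertex, by planarity, and it would be an interior vertex.
From this vertex both passages follow $T_x$ towards $x$ until they first reach $\Gamma_R$. They would
then have a common end in $H_R$, a contradiction.

(ii) Join the two triangles by a dual path that crosses only interior edges of $R$. By the definition of
enclosure (Section~\ref{sec:technical}), this path crosses every passage an even number of times. Let
$e=yy'$ be an edge of $F$. The interior edges on the closed walk formed by $\pi(x,y)$, $e$ and
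$\pi(y',x)$ are exactly the edges of the passages of these two paths. So the dual path crosses this walk
an even number of times, and the two triangles are on the same side of the fundamental cycle of $e$.
This holds for every $e\in F$.
\end{proof}

By (i), Lemma~\ref{lem:chords} applies to the passages. It gives a structure of size $O(k^7L^2)$ that
identifies, in $O(L^2)$ time, the set of passages enclosing $f$. By (ii), a table of size $O(k^2)$
translates this set into a component of $T_x^*-F$. Summing over the $O(k^2L)$ regions of Step 2, the
locator for $(x,F)$ has size $O(k^9L^3)$. This completes the proof of Theorem~\ref{thm:locator}.

\section{Technical contributions}\label{sec:technical}

In this section $H$ is a plane graph with positive weights and unique shortest paths. It has $m<2n$
inner faces, all triangles, and its outer face is bounded by a simple cycle $v_0,\ldots,v_{N-1}$. Then
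$H$ has at most $3m$ edges, and $N<k^L$. {\em Boundary edge} $c$ is the edge from $v_c$ to
$v_{(c+1)\bmod N}$. We write $T_a$ for the shortest path tree of $v_a$ in $H$.

For $0\le a<b<N$, the {\em chord} $[a,b]$ is the shortest path from $v_a$ to $v_b$. Together with the
boundary edges $a,\ldots,b-1$ it forms a closed walk. The chord {\em encloses} a triangle $f$ if a dual
path from $f$ to the outer face crosses this walk an odd number of times. Two chords {\em interleave}
if they have the form $[a,b]$ and $[a',b']$ with $a<a'<b<b'$. Our goal is the following lemma.

\begin{lemma}\label{lem:chords}
There is a structure for $H$, of size $O(mkL^2)$, with the following property. For every set of $O(k)$
chords, no two of which interleave, there is an additional structure of size $O(k^7L^2)$ that is given
a triangle $f$ and returns in $O(L^2)$ time a number which determines the set of chords enclosing $f$.
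The number comes from a range of size $O(k^2)$.
\end{lemma}

We first study the enclosure relation, then give a table-driven comparison of monotone vectors, and
finally combine the two.

\subsection{Chords in a disc}\label{sec:disc}

The next property is immediate from the definition.

\begin{property}[Exit property]\label{prop:exit}
Suppose that a dual path from $f$ crosses no edge of the chord $[a,b]$, and first reaches the outer face
through boundary edge $c$. Then $[a,b]$ encloses $f$ if and only if $a\le c<b$.
\end{property}

\begin{lemma}\label{lem:order}
Let the chord $[a,b]$ enclose $f$.
\begin{enumerate}
\item If $a'\le a$ and $b\le b'$, then $[a',b']$ encloses $f$.
\item If $b\le a'<b'$, then $[a',b']$ does not enclose $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $i$, let $c_i$ be the boundary edge through which the path from $f$ in $T_i^*$ reaches the
outer face. Any chord $[i,j]$ lies in both $T_i$ and $T_j$. By Property~\ref{prop:exit}, it encloses $f$
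if and only if $i\le c_i<j$, and also if and only if $i\le c_j<j$. The first condition survives when $j$
is increased, and the second when $i$ is decreased. This proves (i). If (ii) failed, then by (i) the
chord $[b,b']$ would enclose $f$, and we would have both $c_b<b$ and $b\le c_b$.
\end{proof}

For $a\in[0,k^L)$, define the {\em threshold} $\theta_f(a)$ to be the least $b$ such that $[a,b]$ is a
chord enclosing $f$, and let $\theta_f(a)=N$ if there is none. By Lemma~\ref{lem:order}(i), the function
$\theta_f$ is non-decreasing, and
\begin{equation}\label{eq:threshold}
\mbox{the chord $[a,b]$ encloses $f$}\iff\theta_f(a)\le b.
\end{equation}
We cannot afford to store these functions explicitly. However, on a short block most of them are
constant or coincide with one another.

\begin{lemma}\label{lem:restrict}
For each level, there are $O(m)$ pairs $(I,g)$ such that $I$ is a block of that level and $g$ is a
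non-constant restriction of some $\theta_f$ to $I$.
\end{lemma}

\begin{proof}
Let $yz$ be an edge. The shortest path from $v_a$ to $z$ ends with this edge exactly when $y$ is a child
of $z$ in the shortest path tree of $z$, and $v_a$ is in the subtree of $y$. This subtree and its complement
are disjoint and connected, so they cannot alternate around the outer cycle. Hence these values of $a$ form
a cyclic interval. The same holds with $y$ and $z$ exchanged. So as $a$ runs from $0$ to $N-1$, the edge
enters or leaves $T_a$ at most four times.

All thresholds equal $N$ from position $N-1$ on, so we need only consider blocks $I$ for which
$I'=I\cap[0,N)$ is non-empty. Call an edge {\em active} in $I$ if it belongs to $T_a$ for some but not all
$a\in I'$. An edge is active in at most four blocks of the given level. Let $I$ have $s$ active edges, and
delete them from $T^*_{\min I}$. At most $s+1$ components remain, and their edges belong to no $T_a$ with
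$a\in I'$.

Consider a component that does not contain the outer face. Any two of its triangles are joined by a dual
path that crosses no boundary edge, and no chord $[a,b]$ with $a\in I'$. So their thresholds agree on $I$.
Next let $f$ be in the component of the outer face, and let its path in this component reach the outer face
through boundary edge $c$. By Property~\ref{prop:exit}, for $a\in I$ we have $\theta_f(a)=c+1$ if $a\le c$, and
$\theta_f(a)=N$ otherwise. This function is constant on $I$ unless $c\in I'$. Thus $I$ has at most $s+|I'|$
non-constant restrictions, and the sum over the blocks of the level is at most $12m+N=O(m)$.
\end{proof}

The next lemma is what keeps our tables small.

\begin{lemma}\label{lem:patterns}
Given any $q$ chords, associate with each triangle the subset of these chords that enclose it. Then at most
$(q+1)^2$ different subsets occur.
\end{lemma}

\begin{proof}
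Let $U$ be the union of the chords, and insert them one at a time. By Property~\ref{prop:meet}, applied in $H$,
the $i$-th chord meets the earlier ones in at most $i-1$ subpaths. So it creates at most $i$ new faces, and $U$
has at most $q^2$ bounded faces. Two triangles in the same bounded face of $U$ are joined by a dual path that
crosses neither $U$ nor the outer cycle, so they have the same subset. A triangle in the unbounded face of $U$
has a dual path to the outer face that avoids $U$. By Property~\ref{prop:exit}, its subset is determined by the
position of the exit edge among the $2q$ ends of the chords, which leaves $2q+1$ possibilities.
\end{proof}

\subsection{Comparing monotone vectors}\label{sec:vectors}

Let $\mathbf{x}=(x_1,\ldots,x_k)$ have entries in $[0,k^L)$, and let $J$ be a block of positive level. The
{\em $J$-profile} of $\mathbf{x}$ records, for every $j$, whether $x_j$ is below $J$, above $J$, or inside $J$, and
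in the last case which child of $J$ contains it.

\begin{lemma}\label{lem:vectors}
Let $\mathcal{X}$ be a family of non-decreasing vectors that has at most $p$ different $J$-profiles for every
block $J$ of positive level. Every $\mathbf{x}\in\mathcal{X}$ can be represented in $O(kL)$ words, and every
non-increasing vector $\mathbf{y}\in[0,k^L)^k$ in $O(kLp)$ words, so that the number of indices $j$ with
$x_j\le y_j$ can be computed from the two representations in $O(L)$ time.
\end{lemma}

\begin{proof}
For each $J$, number the $J$-profiles of $\mathcal{X}$ by $1,\ldots,p$. For each of the at most $kL$ blocks $J$ of
positive level that contain an entry of $\mathbf{x}$, the representation of $\mathbf{x}$ holds the number of its
$J$-profile. For each such block that contains an entry of $\mathbf{y}$, the representation of $\mathbf{y}$ holds a
table with $p$ entries. Both are kept in dictionaries.

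The computation maintains a block $J$ of positive level that contains both $x_i$ and $y_i$ for some index $i$.
Initially $J=[0,k^L)$. It looks up the $J$-profile of $\mathbf{x}$ in the table of $\mathbf{y}$ for $J$. If for some
$j$ the entries $x_j$ and $y_j$ lie in a common child of $J$ of positive level, then the table names such a child,
and we continue with it.

Otherwise we claim that the profile and $\mathbf{y}$ determine every comparison, so that the table can hold the
answer. For $j\le i$ the entry $x_j$ is not above $J$ and $y_j$ is not below $J$. For $j\ge i$ the entry $x_j$ is not
below $J$ and $y_j$ is not above $J$. So $x_j$ and $y_j$ are never both below $J$ or both above $J$. If they lie in a
common child, then this child has level $0$ and they are equal. In all remaining cases they lie in different
intervals of the partition used by the profile, and their order is known. The computation ends after at most $L$
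lookups.
\end{proof}

\subsection{Searching among chords}\label{sec:search}

We can now prove Lemma~\ref{lem:chords}.

\paragraph{The structure for $H$.}
For a block $I$ of positive level, let $\alpha_1<\cdots<\alpha_k$ be the least elements of its children, and let
$\mathcal{X}_I$ be the family of vectors $(\theta_f(\alpha_1),\ldots,\theta_f(\alpha_k))$ over all triangles $f$. The
$J$-profile of such a vector is determined by $k(k+1)$ conditions of the form $\theta_f(\alpha)\le\gamma$. If
$\alpha<\gamma<N$, then by (\ref{eq:threshold}) this condition says that $[\alpha,\gamma]$ encloses $f$. Otherwise it
does not depend on $f$. By Lemma~\ref{lem:patterns}, $\mathcal{X}_I$ has $p=O(k^4)$ different $J$-profiles, and so
Lemma~\ref{lem:vectors} applies to it.

We keep one {\em record} for each pair $(I,g)$ of Lemma~\ref{lem:restrict}, at every level. The record holds the
representation of $(g(\alpha_1),\ldots,g(\alpha_k))\in\mathcal{X}_I$. For each child $I'$ of $I$, it also holds the value
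of $g$ on $I'$ if $g$ is constant there, and otherwise a pointer to the record of the restriction of $g$ to $I'$. Each
triangle $f$ holds the same information for $\theta_f$ on the block $[0,k^L)$. There are $O(mL)$ records of size
$O(kL)$, as required.

Finally, $f$ stores its {\em anchor}, which is the largest $c$ with $\theta_f(c)<N$, or $0$ if there is none. Every
chord $[a,b]$ that encloses $f$ satisfies $a\le c<b$. The first inequality holds by the choice of $c$, and the second
by Lemma~\ref{lem:order}(ii).

\paragraph{The structure for a set of chords.}
For any $c$, the given chords $[a,b]$ with $a\le c<b$ are nested, since they do not interleave. We call them the
{\em chain} of $c$. There are $O(k)$ different chains, and a rank query among the ends of the chords finds the chain
of a given $c$. Only chords in the chain of the anchor of $f$ can enclose $f$. Write this chain as
$[a_1,b_1],\ldots,[a_q,b_q]$, with
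$$a_1\le\cdots\le a_q\qquad\mbox{and}\qquad b_1\ge\cdots\ge b_q.$$
By Lemma~\ref{lem:order}(i), the chords that enclose $f$ form a prefix of it. We will return the index of the chain
and the length of this prefix, for which there are $O(k^2)$ possibilities.

For each chain we store rank structures for the $a_i$ and for the $b_i$. Define the non-increasing function
$$\beta(\alpha)=\max\{b_i:a_i\ge\alpha\},$$
where the maximum of the empty set is $0$. For each of the $O(kL)$ blocks $I$ of positive level that contain some
$a_i$, we store the representation of $(\beta(\alpha_1),\ldots,\beta(\alpha_k))$ given by Lemma~\ref{lem:vectors} for
$\mathcal{X}_I$. It has size $O(k^5L)$. The total over all chains is $O(k^7L^2)$.

\paragraph{Query.}
The search relies on two observations, valid for every $\alpha$.
\begin{enumerate}
\item If $\theta_f(\alpha)\le\beta(\alpha)$, then every chord of the chain with $a_i<\alpha$ encloses $f$. Indeed,
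thresholds are positive, so $\beta(\alpha)=b_j$ for some $j$ with $a_j\ge\alpha>a_i$. Then
$\theta_f(a_i)\le\theta_f(\alpha)\le b_j\le b_i$.
\item If $\theta_f(\alpha)>\beta(\alpha)$, then no chord of the chain with $a_i\ge\alpha$ encloses $f$. Indeed,
$\theta_f(a_i)\ge\theta_f(\alpha)>\beta(\alpha)\ge b_i$.
\end{enumerate}
We maintain a block $I$ such that all chords of the chain with $a_i<\min I$ enclose $f$, and none with $a_i>\max I$
does. We also maintain the record of the restriction of $\theta_f$ to $I$, or its value if it is constant. Initially
$I=[0,k^L)$.

Suppose that $I$ contains some $a_i$ and that $\theta_f$ is not constant on $I$. Then both representations for $I$ are
available, and Lemma~\ref{lem:vectors} gives the number $s$ of indices $j$ with $\theta_f(\alpha_j)\le\beta(\alpha_j)$.
By monotonicity these are the first $s$ indices. We replace $I$ by its child number $\max\{s,1\}$. Observations (i) and
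(ii) show that the invariant is preserved, and the current record supplies the information for the child.

After at most $L$ such moves, each taking $O(L)$ time, either $I$ contains no $a_i$ or $\theta_f$ is constant on $I$. Let
$i_0$ be the number of chords with $a_i<\min I$, and $i_1$ the number with $a_i\le\max I$. If $i_0=i_1$, then the prefix
has length $i_0$. Otherwise $\theta_f$ has a known constant value $\theta$ on $I$. By (\ref{eq:threshold}), a chord with
$i_0<i\le i_1$ encloses $f$ exactly when $b_i\ge\theta$. So the length of the prefix is the median of $i_0$, $i_1$ and
$|\{i:b_i\ge\theta\}|$, and these three numbers are found by rank queries. The query takes $O(L^2)$ time in all, which
completes the proof of Lemma~\ref{lem:chords}.

\end{document}
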